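\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Bn}{\mathbf n}
\newcommand{\Bt}{\mathbf t}
\newcommand{\Bi}{\mathbf i}
\newcommand{\CP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CB}{\mathcal B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\Gsl}{\mathfrak{sl}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
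\DeclareMathOperator{\ad}{ad}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title[Fock spaces, tensor products and James's conjecture]
{Fock spaces, tensor products and James's conjecture\\ in every quantum characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each composition $\Bn$ of the quantum characteristic $n$, Chuang and Tan attached a family of submatrices of the decomposition matrices of Schur algebras. They showed that these agree with their characteristic zero counterparts if every part of $\Bn$ is at most $2$. We identify these submatrices, for all $\Bn$ and in every characteristic $p$, with $p$-canonical bases of tensor products, and we prove that the condition on $\Bn$ is necessary for every $p>0$. We also show that James's conjecture fails for every $n\ge2$ and all large $p$, which settles the open cases $n=2$ and $n=3$. The counterexamples have weight $O(\log^2p)$. For large $n$, and in particular for the symmetric groups, we obtain weight $O(\log p)$.
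\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a field of characteristic $p$, and let $v\in\F^\times$ have quantum characteristic $n\ge 2$. The decomposition numbers $d^{\,p}_{\lambda\mu}$ of the $v$-Schur algebras over $\F$ include those of the Hecke algebras of type $A$ and, for $n=p$, those of the symmetric groups. For $p=0$ they are computed by the canonical basis of the Fock space \cite{LT,VV1}. For $p>0$ one has $d^{\,p}_{\lambda\mu}\ge d^{\,0}_{\lambda\mu}$, and a basic problem is to decide when equality holds.

James \cite{Ja} conjectured equality for partitions of size less than $np$; the blockwise form of his conjecture asks only for $n$-weight less than $p$. Williamson \cite{Wi1} disproved this for $n=p$. His families of counterexamples have weight $\binom N2$ with $p$ exponential in $N$, so their weight is of order $\log^2p$. Speyer \cite{Sp} has since found by computer a counterexample with $(n,p)=(4,7)$, and he reports further examples due to Mathas. He notes that none is known for $n=2$ or $n=3$, and asks whether the conjecture holds in these cases.

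On the positive side, the work of Kleshchev \cite{Kl}, Chuang, Miyachi and Tan \cite{CMT}, and Tan and Teo \cite{TT} gives equality when $\lambda$ and $\mu$ differ in nodes of a single residue. Chuang and Tan \cite{CT} placed this in a wider setting. A composition $\Bn=(n_1,\dots,n_r)$ of $n$ divides the partitions into finite sets $\CP_\Bt$, each indexing a basis of a tensor product of modules for $\Gsl_{n_1}\oplus\dots\oplus\Gsl_{n_r}$. They proved that the canonical basis of the Fock space projects onto that of the tensor product \cite[Theorem 5.2]{CT}. They then proved that $d^{\,p}_{\lambda\mu}=d^{\,0}_{\lambda\mu}$ on $\CP_\Bt$ provided that $n=p$ and every $n_j\le2$ \cite[Theorem 6.1]{CT}. Bowman and Speyer \cite{BS} extended this to diagrammatic Cherednik algebras, still for non-adjacent residues only. Williamson's examples show that some hypothesis is needed when $\Bn=(p)$ and $p$ is a suitable large prime.

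This paper has three main results. The first removes all hypotheses on $n$, $p$ and $\Bn$ from the comparison with tensor products (Theorem \ref{T:tensor}). For $\lambda,\mu\in\CP_\Bt$ we show that
\[
d^{\,p}_{\lambda\mu}=\prod_{j=1}^r d^{\,\Bt_j,p}_{\lambda^{(j)}\mu^{(j)}},
\]
where the $j$-th factor is a coefficient of the $p$-canonical basis of a tensor product of exterior powers for $\Gsl_{n_j}$. The same holds for graded decomposition numbers.

The second is that, in \emph{every} positive characteristic, $d^{\,p}_{\lambda\mu}=d^{\,0}_{\lambda\mu}$ holds on all the sets $\CP_\Bt$ if and only if every $n_j\le2$ (Theorem \ref{T:sharp}). One part $n_j\ge3$ is enough to produce a failure in weight $O(\log^2p)$.

The third is that James's conjecture is false for every $n\ge2$ and all $p$ beyond an absolute bound (Theorem \ref{T:James} and Corollary \ref{C:James}). The case $n=2$ cannot be detected on any $\CP_\Bt$ and needs its own construction. A further construction lowers the weight to $O(\log p)$ once $n$ exceeds a constant multiple of $\log p$. Thus, for the symmetric groups, the exceptional primes grow at least exponentially in the weight itself, rather than in its square root.

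The first result is an application of the uniqueness theorem of Losev and Webster \cite{LW}. For one residue the relevant subquotient categories were studied by Losev \cite{Lo}; see also \cite{EL,RW} for descriptions of $d^{\,p}_{\lambda\mu}$ by affine $p$-Kazhdan--Lusztig polynomials. Most of the work lies in the other two results. We take two ideas from Williamson \cite{Wi1,Wi2}: to seek a smooth fibre whose intersection form is a single Euler number, and to obtain large primes from products of $2\times2$ matrices. Our fibres are of a different kind, and resemble those in Nakajima's graded quiver varieties \cite{Na}. Their Euler numbers include all Littlewood--Richardson coefficients, using only two adjacent residues, as well as the numbers of perfect matchings of hexagonal chains. The way we encode partitions by flags is modelled on \cite{DW,DSW}. For related contrasts between $\Gsl_2$ and $\Gsl_3$ in characteristic zero, see \cite{KK,GLTV}.

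Section \ref{S:prelim} collects the results that we quote. Section \ref{S:parabolic} contains the comparison with tensor products. In Section \ref{S:setup} we attach an Euler number to certain graded data and show that its prime divisors change decomposition numbers. We compute three families of these numbers in Section \ref{S:Euler} and find their prime divisors in Section \ref{S:primes}. The conclusions are drawn in Section \ref{S:decomp}.

\section{Preliminaries}\label{S:prelim}

Throughout, $n\ge2$, and the constants in the $O$-notation are absolute.

\subsection{Partitions and abaci}
Given $s\in\Z$, we display a partition $\lambda$ by beads at the positions $\lambda_j+s-j$ for $j\ge1$. Position $in+k$, with $0\le k<n$, lies in row $i$ and on runner $k$. The node $(j,c)$ has residue $c-j+s$ modulo $n$, so adding a $k$-node moves a bead from runner $k-1$ to runner $k$.

We write $\mu\ge_J\lambda$ if $\lambda$ is reached from $\mu$ by a sequence of \emph{Jantzen moves}. Such a move replaces two beads $b,b'$ by $b-un$ and $b'+un$, where $u\ge1$ and $b>b'+un$. If $\mu\ge_J\lambda$, then $\mu$ dominates $\lambda$ and has the same $n$-core and $n$-weight.

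Let $\Bn=(n_1,\dots,n_r)$ be a composition of $n$, and put $\sigma_j=n_1+\dots+n_j$. The \emph{section} $(i,j)$ consists of the positions in row $i$ on the runners $\sigma_{j-1},\dots,\sigma_j-1$. Let $\Bt_\lambda(i,j)$ be the number of beads in it. This function determines $s$, and we put $\CP_\Bt=\{\lambda\mid\Bt_\lambda=\Bt\}$. We write $\Bt_j=\Bt(-,j)$, and $\lambda^{(j)}$ for the configuration of beads on the $j$-th group of runners.

For fixed $s$, put $\Bt>\Bt'$ if $\Bt$ is larger at the last section where the two differ. By \cite[Corollary 4.2 and Lemma 5.1]{CT}:
\begin{itemize}
\item $\Bt_\lambda=\Bt_\mu$ if and only if $\lambda$ and $\mu$ have the same nodes of each residue $\sigma_j$;
\item $\mu\ge_J\lambda$ implies $\Bt_\mu\ge\Bt_\lambda$.
\end{itemize}

\subsection{Schur algebras}\label{SS:Schur}
We take $\F$ algebraically closed. It has an element $v$ of quantum characteristic $n$ exactly when $p=n$ or $p\nmid n$, and we always assume this. Let $\CC$ be the sum of the module categories of the $v$-Schur algebras $S_v(m,m)$. It is a highest weight category, and $d^{\,p}_{\lambda\mu}=[\Delta(\lambda):L(\mu)]$. We use James's labelling, so that $d^{\,p}_{\lambda\mu}\ne0$ implies $\mu\ge_J\lambda$, by the Jantzen sum formula.

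For $n$-regular $\mu$ we have $d^{\,p}_{\lambda\mu}=[S^\lambda:D^\mu_p]$, where $S^\lambda$ and $D^\mu_p$ are the Specht and simple modules of the Hecke algebra. Let $\ad_{\nu\mu}$ be the multiplicity of $D_p^\mu$ in a reduction of $D_0^\nu$. Then $\ad_{\nu\nu}=1$ and $d^{\,p}_{\lambda\mu}=\sum_\nu d^{\,0}_{\lambda\nu}\ad_{\nu\mu}$; see \cite{Ja,Ma}. Hence, for distinct $n$-regular $\lambda$ and $\mu$,
\begin{equation}\label{E:adj}
d^{\,p}_{\lambda\mu}\ge d^{\,0}_{\lambda\mu}+\ad_{\lambda\mu}.
\end{equation}

The exact functors $\sE_k$ and $\sF_k$ of $k$-restriction and $k$-induction define a categorical Kac--Moody action on $\CC$. The module $\sF_k\Delta(\lambda)$ has a standard filtration with one factor for each addable $k$-node, and $\sE_k\Delta(\lambda)$ has one with a factor for each removable $k$-node \cite{CR,Ro,Wa}.

By a \emph{graded lift} of a highest weight category with such an action, we mean a grading of an underlying algebra with two properties. There is a graded duality fixing a graded form of each simple module. The $\sF_k$ lift to graded functors on which the Khovanov--Lauda--Rouquier (KLR) generators act with their usual degrees. Graded lifts of $\CC$ are constructed in \cite{SW,We2}; see also \cite{BS}. We need them only for the graded assertion of Theorem \ref{T:tensor}.

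\subsection{Tensor product categorifications}\label{SS:TPC}
Let $\mathfrak g=\bigoplus_j\Gsl_{n_j}$, and let $\Omega_1,\dots,\Omega_l$ be $\mathfrak g$-modules, each an outer tensor product of exterior powers of the natural modules. The monomial basis of $\Omega_1\otimes\dots\otimes\Omega_l$ is labelled by tuples $\omega=(\omega_1,\dots,\omega_l)$ of weights. Put $\omega\succeq\omega'$ if $\omega_1+\dots+\omega_i\le\omega'_1+\dots+\omega'_i$ for all $i$, with equality for $i=l$.

A \emph{tensor product categorification} is a highest weight category over $\F$ with this poset, together with a categorical $\mathfrak g$-action by exact functors with nilpotent dots. One requires that $\sE_k\Delta(\omega)$ and $\sF_k\Delta(\omega)$ have standard filtrations which lift the action of the Chevalley generators on the monomial basis. The remaining axiom of \cite[\S3.2]{LW}, on the associated graded category, is automatic because the $\Omega_i$ are minuscule.

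\begin{theorem}[\cite{LW,We1}]\label{T:LW}\hfill
\begin{enumerate}
\item The modules of Webster's tensor product algebra form a tensor product categorification with a graded lift. This algebra is defined and split over the prime field.
\item Any two categorifications of the same tensor product are related by a strongly equivariant equivalence which preserves the labels.
\item Let $Y$ be the sum of the images, under all monomials in the $\sF_k$, of the simple object of highest weight. Then $\End(Y)$ is the cyclotomic KLR algebra of that weight, and $\Hom(Y,-)$ is fully faithful on projectives.
\end{enumerate}
\end{theorem}

The scalars in the KLR relations play no role here, since the Dynkin diagram is a forest. The classes of the indecomposable projectives form the \emph{$p$-canonical basis} of the tensor product. For $\Gsl_{n_j}$ and $\bigotimes_i\bigwedge^{\Bt(i,j)}\C^{n_j}$, with factors in order of increasing $i$, we denote the decomposition numbers by $d^{\,\Bt_j,p}_{\lambda^{(j)}\mu^{(j)}}$. Their graded versions are $d^{\,\Bt_j,p}_{\lambda^{(j)}\mu^{(j)}}(q)$. Trivial factors are omitted.

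\subsection{KLR algebras and flags}\label{SS:KLR}
Let $R_\beta$ be the KLR algebra over $\Z$ of dimension vector $\beta$ for the cyclic quiver with arrows $k\to k+1$, $k\in\Z/n$. It has an idempotent $e(\Bi)$ for each word $\Bi$ of content $\beta$. Our modules have finite rank and nilpotent dots, and we say that $D$ \emph{contains} $\Bi$ if $e(\Bi)D\ne0$. Over any field, the following hold.
\begin{enumerate}
\item[(K1)] The blocks of the Hecke algebra are quotients of KLR algebras, and the character of $S^\lambda$ is the sum of the residue sequences of the standard $\lambda$-tableaux \cite{BK}.
\item[(K2)] The characters of the simple modules are linearly independent \cite[\S3.2]{KL}.
\item[(K3)] Let $D$ be simple, and suppose that none of its words begins with $c+1$ copies of $k$. Then the sum of the word spaces beginning with $k^c$, as a module for the remaining strands, is zero or has $c!$ composition factors, all isomorphic \cite[\S3.2]{KL}.
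\item[(K4)] For a skew shape, the sum of the residue sequences of the standard tableaux is the character of a quotient of the module induced from the one-dimensional modules of the rows \cite{Mu}.
\end{enumerate}

Let $x$ be a nilpotent complex representation of dimension vector $\beta$, and let $\Sigma$ be a small transversal slice to its orbit. Consider the smooth variety of pairs consisting of a representation and a composition series whose factors, read from the top, are given by $\Bi$. Let $\CB_\Bi\subseteq\Sigma_\Bi$ be the preimages of $x$ and $\Sigma$ in this variety. Then $\Sigma_\Bi$ is a complex manifold which retracts onto $\CB_\Bi$. Working with integral homology modulo torsion, we have the push-forward map
\[
\iota\colon M=\bigoplus_\Bi H_*(\CB_\Bi)\longrightarrow M'=\bigoplus_\Bi H^{BM}_*(\Sigma_\Bi)\cong\bigoplus_\Bi H^*(\CB_\Bi).
\]
If $\CB_\Bi$ is smooth, then on that summand $\iota$ is multiplication by the Euler class of the normal bundle of $\CB_\Bi$ in $\Sigma_\Bi$.

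\begin{prop}\label{P:geom}\hfill
\begin{enumerate}
\item The map $\iota$ is a homomorphism of $R_\beta$-modules, where $e(\Bi)$ projects onto the summands indexed by $\Bi$.
\item The image of $\iota\otimes\C$ is zero or simple.
\item Let $I(x)$ be the complex module induced from the one-dimensional modules whose words are the residue sequences of the Jordan blocks of $x$. Every composition factor of $I(x)$ is one of $M\otimes\C$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 3.6]{VV2}, $R_\beta\otimes\C$ is the equivariant convolution algebra of these varieties. Up to sign, the generators correspond to fundamental classes and to Chern classes of line bundles. These classes are integral, which gives (1). By \cite[\S\S8.5--8.6]{CG}, the image of $\iota\otimes\C$ is the multiplicity space of the intersection complex of the orbit of $x$. Stabilisers are connected, so (2) follows.

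For (3), the torus which scales the Jordan blocks has one fixed point on $\CB_\Bi$ for each way of writing $\Bi$ as a shuffle of their words. Taking Euler characteristics shows that the character of $I(x)$ is the difference of the characters of the even and odd parts of $M\otimes\C$. Now apply (K2).
\end{proof}

\subsection{Schur classes}
For a virtual bundle $\xi$, let $s_\theta(\xi)$ be the Schur function of its Chern roots. In $K$-theory an integer denotes a trivial bundle. If $\theta\subseteq(b^m)$, let $\theta^c=(b-\theta_m,\dots,b-\theta_1)$. Then
\begin{equation}\label{E:rect}
s_{(b^m)}(\xi+\xi')=\sum_{\theta\subseteq(b^m)}s_{\theta^c}(\xi)\,s_\theta(\xi').
\end{equation}

Let $E$ and $Q$ be vector bundles on a smooth variety. Let $\pi$ be the Grassmann bundle of rank $a$ subbundles $A\subseteq E$, and put $\alpha=\rk Q-\rk E+a$. For $\theta$ with at most $a$ parts, the Gysin formula of J\'ozefiak, Lascoux and Pragacz (see \cite[Chapter 4]{FP}) gives
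\begin{equation}\label{E:Gysin}
\pi_*\bigl(s_\theta(A^*)\,\ctop(A^*\otimes Q)\bigr)=s_{\theta+(\alpha^a)}(E^*-Q^*).
\end{equation}
The right side is zero if $\theta_a+\alpha<0$. For a partition $\gamma$ we write $\partial_i\gamma=1+\gamma_i-\gamma_{i+1}$.

\begin{lemma}\label{L:arms}
Let $\gamma$ have at most $m$ parts.
\begin{enumerate}
\item Put $A_0=0$. For $i=1,\dots,m$ in turn, let $A_i$ range over the rank $i$ subbundles of a bundle of class $A_{i-1}+\partial_i\gamma$. On the resulting tower, $\int s_\theta(A_m^*)=\delta_{\theta\gamma}$.
\item Suppose that $\gamma_m=0$, and let $A_1\subset\dots\subset A_m$ be the universal flag in a bundle $A_m$ of rank $m$. Then $\prod_{i<m}\ctop(A_i^*)^{\partial_i\gamma}$ pushes forward to $s_\gamma(A_m^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), formula \eqref{E:Gysin} sends $s_\theta(A_m^*)$ to $s_{\theta-(\gamma_m^m)}(A_{m-1}^*)$. This vanishes unless $\theta_m=\gamma_m$, and we continue by induction. In (2), integrate over $A_1,A_2,\dots$ in turn. The $i$-th step adds $\gamma_i-\gamma_{i+1}$ columns of length $i$.
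\end{proof}

\section{Restriction to parabolic subalgebras}\label{S:parabolic}

\begin{theorem}\label{T:tensor}
Let $p\ge0$, let $\Bn$ be any composition of $n$, and let $\lambda,\mu\in\CP_\Bt$. Then
\[
d^{\,p}_{\lambda\mu}=\prod_{j=1}^r d^{\,\Bt_j,p}_{\lambda^{(j)}\mu^{(j)}}.
\]
In any graded lift of $\CC$, the corresponding graded decomposition number is $\prod_j d^{\,\Bt_j,p}_{\lambda^{(j)}\mu^{(j)}}(q)$.
\end{theorem}

\begin{proof}
Let $\CC_{\ge\Bt}$ be the Serre subcategory generated by the $L(\nu)$ with $\Bt_\nu\ge\Bt$, and define $\CC_{>\Bt}$ similarly. Since $\nu\mapsto\Bt_\nu$ respects $\ge_J$, each of these contains $\Delta(\nu)$ whenever it contains $L(\nu)$. The quotient $\CC_\Bt=\CC_{\ge\Bt}/\CC_{>\Bt}$ is a highest weight category with labels $\CP_\Bt$ and decomposition numbers $d^{\,p}_{\lambda\mu}$.

Let $k$ be a residue other than the $\sigma_j$. Adding or removing a $k$-node does not change $\Bt_\nu$. As $\sE_k$ and $\sF_k$ are exact, they preserve both subcategories. So $\CC_\Bt$ inherits a categorical action of $\mathfrak g=\bigoplus_j\Gsl_{n_j}$. Reading the abacus row by row identifies $\CP_\Bt$ with the monomial basis of $\bigotimes_i\Omega_i$, where $\Omega_i$ is the outer product of the $\bigwedge^{\Bt(i,j)}\C^{n_j}$. The filtrations of \S\ref{SS:Schur} are then those required in \S\ref{SS:TPC}.

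We must also compare the orders. A chain of Jantzen moves between two elements of $\CP_\Bt$ stays in $\CP_\Bt$. If the move $(b,b')\mapsto(b-un,b'+un)$ preserves $\Bt$, then $b$ and $b'+un$ lie in the same section. The move therefore adds a positive root of $\mathfrak g$ to the weight of one row and subtracts it from the weight of an earlier row. Thus $\mu\ge_J\lambda$ implies $\lambda\succeq\mu$, and $\CC_\Bt$ is a tensor product categorification.

The tensor product over $j$ of Webster's algebras for the $\Bt_j$ gives another categorification of the same module, because $\succeq$ is the product of the orders for the $\Gsl_{n_j}$. Theorem \ref{T:LW}(2) now proves the first assertion.

For the second, note that a graded lift of $\CC$ induces one of $\CC_\Bt$. Following an idea from \cite{BLW}, we show that all graded lifts of a tensor product categorification have the same graded decomposition matrix $D$. By Theorem \ref{T:LW}(3), the graded Cartan matrix records the homomorphisms between the modules $\Hom(Y,P(\lambda))$ over the graded cyclotomic KLR algebra. These modules are indecomposable, and Theorem \ref{T:LW}(2) determines them as ungraded modules. Their gradings are therefore unique up to shift. So the Cartan matrices of two lifts satisfy $c'_{\lambda\mu}=q^{u_\lambda-u_\mu}c_{\lambda\mu}$ for some integers $u_\lambda$. Each Cartan matrix has the form $D^{\mathrm T}D$ by graded reciprocity, and so is symmetric. This forces $c'=c$. Finally, $D^{\mathrm T}D$ determines the unitriangular matrix $D$.
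\end{proof}

For $p=0$ the graded numbers on both sides are coefficients of canonical bases \cite{We2,We3}, and the statement becomes \cite[Theorems 5.2 and 5.5]{CT}. For $p>0$ we obtain the conclusion of \cite[Theorem 6.1]{CT} under a weaker hypothesis.

\begin{cor}\label{C:free}
Suppose that, for each $j$, either $n_j\le2$ or there are at most two rows $i$ with $0<\Bt(i,j)<n_j$. Then $d^{\,p}_{\lambda\mu}=d^{\,0}_{\lambda\mu}$ for all $\lambda,\mu\in\CP_\Bt$.
\end{cor}

\begin{proof}
We show that each factor in Theorem \ref{T:tensor} is independent of $p$. There is nothing to prove if $n_j=1$. If $n_j=2$, apply Theorem \ref{T:tensor} to a composition $(2,1,\dots,1)$, taking $n=p$ when $p>0$. By \cite[Theorems 5.2 and 6.1]{CT} and \cite{VV1}, the factor is then a canonical basis coefficient evaluated at $1$, whatever $p$ is.

Now consider a tensor product of two exterior powers, and write a label as a pair of subsets $\mu=(X_1,X_2)$. If $X_2$ has highest weight, then $\mu$ is maximal for $\succeq$, so $P(\mu)=\Delta(\mu)$. Otherwise choose $k$ with $k\in X_2$ and $k-1\notin X_2$. Form $\lambda$ by replacing $k$ with $k-1$ in each $X_i$ where this is possible, and let $c$ be the number of replacements.

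The weight of $\lambda$ for the $k$-th copy of $\Gsl_2$ is $1$ or $2$, so $\sE_k$ kills its weight category. Hence, for a simple object $L$ of the weight of $\mu$, the object $\sE_k^{(c)}L$ is zero or simple, and determines $L$ in the latter case \cite[\S5]{CR}. By adjunction $\sF_k^{(c)}P(\lambda)$ is indecomposable. It maps onto $\Delta(\mu)$, since $\mu$ is the least label in $\sF_k^{(c)}\Delta(\lambda)$. So it equals $P(\mu)$. This recursion for $[P(\mu)]$ does not involve $p$.
\end{proof}

\section{General setup}\label{S:setup}

Let $V=\bigoplus_{k\in\Z}V_k$ be a finite-dimensional graded complex vector space with an endomorphism $x$ of degree $1$. Reducing degrees modulo $n$ makes $V$ a nilpotent representation of the cyclic quiver; let $\beta$ be its dimension vector. Put
\[
v_k=\dim V_k,\qquad W_k=V_k\cap\ker x,\qquad w_k=\dim W_k.
\]
Thus $w_k$ Jordan blocks end in degree $k$. Let $a=(a_k)_{k\in\Z}$ be a finitely supported sequence of non-negative integers. We call $(V,a)$ \emph{admissible} if
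\begin{equation}\label{E:adm}
v_k+a_k>0\ \Longrightarrow\ xV_j=V_{j+1}\ \text{ for all $j\ge k$ with $j\equiv k$ or $k-1\pmod n$}.
\end{equation}

Write $V_{\le k}=V_k\oplus V_{k-n}\oplus\cdots$ and $V_{>k}=V_{k+n}\oplus V_{k+2n}\oplus\cdots$, and let $y\colon V_{\le k}\to V_{\le k-n}$ be the projection. Define
\[
\CB_a=\{(A_k)\mid A_k\subseteq V_{\le k},\ \dim A_k=a_k,\ xA_k\subseteq A_{k+1},\ yA_k\subseteq A_{k-n}\}.
\]
We also write $A_k$ for the tautological bundles. We assume that $(V,a)$ is admissible and that $\CB_a$ is non-empty. Then $\ell_k=v_k-a_k+a_{k-n}\ge0$. Let $\Bi(a)$ be the word which, for each $k$ in increasing order, has $\ell_k$ copies of the residue of $k$. We call these letters its \emph{$k$-th step}.

Let $Z_a$ be the variety of representations of dimension vector $\beta$ equipped with a descending filtration $(U^k)$ in which $U^{k-1}/U^k$ has dimension $\ell_k$ and is concentrated at the vertex $k$. Let $\Sigma_a\subseteq Z_a$ be the preimage of the slice $\Sigma$ at $x$.

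\begin{lemma}\label{L:fibre}
The fibre of $Z_a$ over $x$ is $\CB_a$. The tangent bundle of $\Sigma_a$, restricted to $\CB_a$, has class
\begin{equation}\label{E:T}
\sum_k A_k^*\,(w_k+A_{k+1}+A_{k-n}-A_k-A_{k+1-n})+\sum_k w_{k+n-1}A_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $U_k$ be the component of $U^k$ at the vertex $k$, and put $u_k=\dim V_{>k}$. A filtration of $x$ amounts to subspaces $U_k$ of dimension $a_k+u_k$ with $U_k\subseteq U_{k-n}$ and $xU_k\subseteq U_{k+1}$.

We claim that $U_k\supseteq V_{>k}$, and argue by induction on $k$. If $V_{>k}=xV_{>k-1}$, the claim follows from the case $k-1$. Otherwise \eqref{E:adm} gives $V_{\le k}=0$ and $a_k=0$, so $U_k=V_{>k}$. Setting $A_k=U_k/V_{>k}$ now identifies the fibre with $\CB_a$.

The variety $Z_a$ is a vector bundle over a product of partial flag varieties, and its tangent bundle has class
\[
\sum_k U_k^*\,(U_{k-n}-U_k)+\sum_k(U_k-U_{k+n})^*\,U_{k+1}.
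\]
Substitute $U_k=A_k+u_k$. The quadratic terms are those of \eqref{E:T}. The coefficients of $A_k^*$ and $A_k$ are $v_k-v_{k+1}$ and $v_{k+n-1}-v_{k+n}$. By \eqref{E:adm}, these equal $w_k$ and $w_{k+n-1}$ when $a_k>0$. The constant term is $\dim Z_0$.

The normal bundle of $\Sigma_a$ in $Z_a$ is trivial, of rank equal to the dimension of the orbit of $x$. So it remains to show that this dimension is $\dim Z_0$. As $\CB_0$ is a point, it suffices to show that this point has an open orbit in $Z_0$. On tangent spaces, this means that every $h\in\End(V)$ of degree $1+jn$, with $j\ge0$, has the form $gx-xg$ with $g$ of degree $jn$. We can solve for $g|_{V_k}$ by descending induction on $k$, because $x\colon V_{k+jn}\to V_{k+jn+1}$ is onto whenever $v_k>0$.
\end{proof}

Suppose that $\CB_a$ is smooth and connected, and let $N$ be its normal bundle in $\Sigma_a$. The \emph{Euler number} of $(V,a)$ is
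\[
\eps(V,a)=\int_{\CB_a}\ctop(N^*).
\]
Whenever we use this notation, smoothness and connectedness are understood.

\begin{prop}\label{P:transfer}
Suppose that $\eps(V,a)$ is a non-zero multiple of $p$. Let $\kappa$ be an $n$-core and let $\Lambda\supseteq\kappa$. Assume that the non-empty rows of $\Lambda/\kappa$ have the residue sequences of the Jordan blocks of $V$, and that $\Lambda/\kappa$ has a standard tableau with residue sequence $\Bi(0)$.

Then there are $n$-regular $\lambda,\mu\ge_J\Lambda$ with $d^{\,p}_{\lambda\mu}>d^{\,0}_{\lambda\mu}$. Both contain $\kappa$, and each of $\lambda/\kappa$ and $\mu/\kappa$ has a standard tableau with residue sequence $\Bi(0)$ or $\Bi(a)$.
\end{prop}

\begin{proof}
The pair $\CB_{\Bi(a)}\subseteq\Sigma_{\Bi(a)}$ is obtained from $\CB_a\subseteq\Sigma_a$ by choosing a complete flag in each $U^{k-1}/U^k$. So its normal bundle is the pull-back of $N$. Now $\ctop(N)$ is $\pm\eps(V,a)$ times the class of a point, and pull-back to a flag bundle is injective on cohomology. Hence $\iota$ is non-zero and divisible by $p$ on $e(\Bi(a))M$. On the other hand $\Sigma_0$ is a point, so $\iota$ is an isomorphism over $\Z$ on the $\Bi(0)$ summands.

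Put $L=\iota(M)$. By Proposition \ref{P:geom}, $L\otimes\C$ is simple. It is the only composition factor of $M\otimes\C$ containing $\Bi(0)$, since $\ker\iota$ does not contain this word. The map $L\otimes\F\to M'\otimes\F$ has $\Bi(a)$ in its kernel and $\Bi(0)$ in its image. Therefore
\begin{equation}\label{E:two}
\text{$L\otimes\F$ has at least two composition factors containing $\Bi(0)$ or $\Bi(a)$.}
\end{equation}

We now pass to the Hecke algebra. The core $\kappa$ is reached from $\emptyset$ through a sequence of cores, the $j$-th of which is obtained by adding all $c_j$ addable nodes of some residue $k_j$. Put $\mathbf k=k_1^{c_1}k_2^{c_2}\cdots$ and $c=\prod_jc_j!$. For a module $D$ in the block of $\Lambda$, let $\sT D$ be the sum of the word spaces beginning with $\mathbf k$. This is an exact functor to $R_\beta$-modules.

A core is the only partition with its content. So, by (K1), the prefix $k_1^{c_1}\cdots k_{j-1}^{c_{j-1}}$ is never followed by more than $c_j$ copies of $k_j$. By (K3), for simple $D$ the module $\sT D$ is zero or has $c$ composition factors, all isomorphic. This holds in every characteristic.

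By hypothesis, some composition factor $D_0^\lambda$ of the complex Specht module $S^\Lambda$ contains $\mathbf k\,\Bi(0)$. The character of $\sT S^\Lambda$ is $c$ times that of the skew shape $\Lambda/\kappa$. By (K2), (K4) and Proposition \ref{P:geom}(3), every composition factor of $\sT S^\Lambda$ occurs in $M\otimes\C$. It follows that $[\sT D_0^\lambda]=c\,[L\otimes\C]$. Comparing characters gives
\[
c\,[L\otimes\F]=\sum_\mu\ad_{\lambda\mu}[\sT D_p^\mu].
\]
Since $\ad_{\lambda\lambda}=1$, \eqref{E:two} gives $\mu\ne\lambda$ such that $\ad_{\lambda\mu}>0$ and $\sT D_p^\mu$ contains $\Bi(0)$ or $\Bi(a)$. Now \eqref{E:adj} gives the strict inequality, and $\mu\ge_J\lambda\ge_J\Lambda$. The tableaux exist by (K1).
\end{proof}

If $V$ is generated by $V_1$ and $a$ is supported in positive degrees, then $(V,a)$ is admissible. We call such a pair \emph{basic}. In this case $V$ is determined by the $w_k$: it has $w_k$ blocks of length $k$.

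\begin{cor}\label{C:basic}
Let $(V,a)$ be basic with $d$ Jordan blocks, and suppose that $\eps(V,a)$ is a non-zero multiple of $p$. Then there are $n$-regular partitions $\lambda$ and $\mu$ of $(n-1)\binom d2+\dim V$ with $d^{\,p}_{\lambda\mu}>d^{\,0}_{\lambda\mu}$.

If moreover $a_k=0$ unless $k\equiv1,2\pmod n$, then for $s=d$ these partitions differ only in nodes of residues $1$ and $2$.
\end{cor}

\begin{proof}
Take $s=d$ and $\kappa_j=(n-1)(d-j)$ for $1\le j\le d$. The first $d$ beads of $\kappa$ are at the positions $n(d-j)$, so $\kappa$ is a core. Form $\Lambda$ by adding the lengths of the Jordan blocks, in decreasing order, to the rows of $\kappa$. The $c$-th node of each row of $\Lambda/\kappa$ has residue $c$. Filling all the first nodes, then all the second nodes, and so on, gives a standard tableau with residue sequence $\Bi(0)$. So Proposition \ref{P:transfer} applies.

For the last assertion, let $\pi$ be $\lambda$ or $\mu$, and fix $i$ with $3\le i\le n$. Since $\pi$ dominates $\Lambda$, it has at most $d$ rows. Let $h_j(\pi)$ be the number of $i$-nodes in row $j$ of $\pi/\kappa$. We show that $h_j(\pi)=h_j(\Lambda)$ for all $j$.

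In the tableau of shape $\pi/\kappa$, the $c$-th node of a row is filled at step $c$ or later. Each step $k\equiv i$ has exactly $v_k$ letters. Counting the $i$-nodes with $c\ge i+un$ gives
\[
\sum_j\max(h_j(\pi)-u,0)\le\sum_j\max(h_j(\Lambda)-u,0)\qquad(u\ge0).
\]
The sequence $h_j(\Lambda)$ is weakly decreasing. Taking $u=h_b(\Lambda)$, we get $\sum_{j\le b}h_j(\pi)\le\sum_{j\le b}h_j(\Lambda)$ for every $b$.

For the reverse inequality, give a bead at position $z$ the height $\lfloor(z-i)/n\rfloor$. The $j$-th bead of $\pi$ has height $d-j-1+h_j(\pi)$. A Jantzen move replaces two heights by two others which lie between them and have the same sum. So it cannot increase the sum of the $b$ largest heights. As $\pi\ge_J\Lambda$, the reverse inequality follows.
\end{proof}

\section{Euler numbers}\label{S:Euler}

If $(V,a)$ is admissible and $a_k>0$, then $xV_k=V_{k+1}$. Hence the sequence
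\begin{equation}\label{E:exact}
0\to W_k\to V_{\le k}\xrightarrow{\ (x,\,y)\ }V_{\le k+1}\oplus V_{\le k-n}\xrightarrow{\ y-x\ }V_{\le k+1-n}
\end{equation}
is exact. We use it to build $\CB_a$ as a tower of Grassmann bundles.

\subsection{Two adjacent residues}

\begin{prop}\label{P:LR}
Let $n\ge3$. Let $\gamma,\rho\subseteq\nu$ be partitions with at most $m$ parts, with $\rho_m=0$ and $|\gamma|+|\rho|=|\nu|$. There is a basic pair $(V,a)$, with $a_k=0$ unless $k\equiv1,2\pmod n$, whose Euler number is the Littlewood--Richardson coefficient $c^\nu_{\gamma\rho}$. It has at most $3(m+\nu_1)$ Jordan blocks, each of length at most $3mn$.
\end{prop}

\begin{proof}
Write $X_t=A_{nt+2}$ and $Y_t=A_{nt+1}$, and take complements in the rectangle $(\nu_1^m)$. Prescribe
\[
\rk X_t=\min(t,m)\quad(0<t<2m),\qquad \rk Y_t=m-|t-2m|\quad(m<t<3m),
\]
and
\begin{gather*}
w_{nt+2}=\partial_t(\gamma^c),\qquad w_{n(m+t)+1}=\partial_t\nu\qquad(1\le t\le m),\\
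w_{n(3m-t+1)}=\partial_t\rho\qquad(1\le t<m).
\end{gather*}
All other $a_k$ and $w_k$ are zero. The bounds on the Jordan blocks are clear.

We claim that $x$ vanishes on every $A_k$. It kills $X_t$, since $a_{nt+3}=0$. For $t>m$ we have $w_{nt+2}=0$, so $y$ is injective on $X_t$. Suppose that $t>m$ and $xY_{t-1}=0$. Then $yxY_t=xyY_t=0$ and $xY_t\subseteq X_t$, so $xY_t=0$. As $Y_m=0$, the claim follows.

By \eqref{E:exact}, each $A_k$ therefore ranges freely over the subbundles of an extension of $A_{k-n}$ by $W_k$. The bundles $X_1,\dots,X_m$ form the tower of Lemma \ref{L:arms}(1) for $\gamma^c$, and $X_t\cong X_m$ for $m\le t<2m$. Independently, $Y_{m+1},\dots,Y_{2m}$ form the tower for $\nu$, and the later $Y_t$ form a complete flag in $Y_{2m}$.

The tangent bundle of $\CB_a$ has class $\sum_kA_k^*(w_k+A_{k-n}-A_k)$. Subtracting this from \eqref{E:T} gives
\begin{align*}
N&=\sum_tY_t^*\,(X_t-X_{t-1})+\sum_kw_{k+n-1}A_k\\
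&=(m+\nu_1-Y_{2m}^*)\,X_m+\sum_{t<m}\partial_t\rho\cdot Y_{3m-t}.
\end{align*}
Now $Y_{2m}$ is a subbundle of $\bigoplus_tW_{nt+1}$, which has dimension $m+\nu_1$. Let $Q$ be the quotient, so that the first term of $N^*$ is $X_m^*\otimes Q$. By \eqref{E:Gysin} with $E=A$, and by \eqref{E:rect},
\[
\ctop(X_m^*\otimes Q)=\sum_\theta s_{\theta^c}(X_m^*)\,s_\theta(Y_{2m}^*).
\]
We apply Lemma \ref{L:arms} three times. Integration over the $X_t$ leaves $s_\gamma(Y^*_{2m})$. Integration over the flag in $Y_{2m}$ multiplies this by $s_\rho(Y^*_{2m})$. The remaining integral extracts the coefficient of $s_\nu$.
\end{proof}

\subsection{Acyclic supports}
Let $\Gamma_a$ be the quiver on $\{k\mid a_k>0\}$ with arrows $k\to k+1$, $k\to k-n$ and $k\to k+n-1$, whenever both ends are vertices. For $n=2$ the arrows $k\to k+1$ are doubled.

\begin{lemma}\label{L:acyclic}
Let $(V,a)$ be admissible. Suppose that $\Gamma_a$ has no oriented cycle, and that $w_k+a_{k+1}+a_{k-n}\ge a_k$ for all $k$. Then $\CB_a$ is a tower of Grassmann bundles. To compute $\eps(V,a)$, start with the class $1$ and eliminate the vertices one at a time, each before the heads of its arrows, by the rule
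\[
s_\theta(A_k^*)\longmapsto s_{\theta+(\alpha_k^{a_k})}\Bigl(\sum_{k\to l}A_l^*\Bigr),\qquad
\alpha_k=w_{k+n-1}-w_k+a_k-\sum_{k\to l}a_l.
\]
This rule is linear over the classes coming from the remaining vertices.
\end{lemma}

\begin{proof}
If $k$ and $k+1-n$ are both vertices, then neither $k+1$ nor $k-n$ is a vertex, since either would complete an oriented triangle. So at each vertex $k$ we have $A_{k+1}=A_{k-n}=0$ or $A_{k+1-n}=0$. In both cases the last map of \eqref{E:exact} kills $A_{k+1}\oplus A_{k-n}$.

Choose the subspaces in an order in which heads of arrows precede tails. Then $A_k$ ranges freely over the subbundles of a bundle $E_k$ of class $w_k+A_{k+1}+A_{k-n}$. By \eqref{E:T},
\[
N^*=\sum_kA_k^*\,(w_{k+n-1}-A_{k+n-1}).
\]
If $k$ and $k+n-1$ are vertices, the first paragraph shows that $A_{k+n-1}\subseteq W_{k+n-1}$. So $Q_k=W_{k+n-1}/A_{k+n-1}$ is a vector bundle for every vertex $k$. Now apply \eqref{E:Gysin} to $E_k$ and $Q_k$.
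\end{proof}

For example, take $n=2$, $w_2=2$ and $a_1=a_2=1$. Then $\eps=2$, and Corollary \ref{C:basic} has $\Lambda=(3,2)$. This recovers the reducibility of $S^{(3,2)}$ in characteristic $2$.

For partitions $\gamma$ and $\nu$ of the same size, let $K(\gamma,\nu)$ be the coefficient of $s_\nu(z_1,z_2,\dots)$ in $s_\gamma(z_1,z_1,z_2,z_2,\dots)$.

\begin{prop}\label{P:double}
Let $n=2$, and let $\gamma$ and $\nu$ have the same size, with at most $m$ and $l$ parts respectively. There is a basic pair with Euler number $K(\gamma,\nu)$. It has $O(m+l+\gamma_1+\nu_1)$ Jordan blocks, each of length less than $2(m+l)$.
\end{prop}

\begin{proof}
Take the complement $\gamma^c$ in $(\gamma_1^m)$ and the complement $\nu^c$ in $(\nu_1^l)$. Put
\[
a_{2i-1}=i\quad(1\le i\le m),\qquad a_{2(m+l-i)}=i\quad(1\le i\le l),
\]
and
\begin{gather*}
w_{2i-1}=\partial_i(\gamma^c)\quad(1\le i<m),\qquad w_{2(m+l-i)+1}=\partial_i(\nu^c)\quad(1\le i<l),\\
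w_{2m-1}=\nu_1+1,\qquad w_{2m}=2l+\gamma_1+\nu_1,\qquad w_{2m+1}=l+\gamma_1.
\end{gather*}
All other $a_k$ and $w_k$ are zero. The quiver $\Gamma_a$ is
\[
1\leftarrow3\leftarrow\dots\leftarrow 2m-1\rightrightarrows 2m\leftarrow 2m+2\leftarrow\dots\leftarrow 2(m+l-1).
\]
Lemma \ref{L:acyclic} applies, with $\alpha_{2m-1}=\gamma_1$ and $\alpha_{2m}=-\nu_1$.

Eliminating $2m-1$ gives $s_{(\gamma_1^m)}(A_{2m-3}^*+2A_{2m}^*)$. The other odd vertices form the tower of Lemma \ref{L:arms}(1) for $\gamma^c$. By \eqref{E:rect}, eliminating them leaves $s_\gamma(2A_{2m}^*)$. By Lemma \ref{L:arms}(2), the even vertices beyond $2m$ contribute the factor $s_{\nu^c}(A_{2m}^*)$. Finally, eliminating $2m$ extracts the coefficient of $s_{(\nu_1^l)}$ in the product. This coefficient is $K(\gamma,\nu)$.
\end{proof}

Our third family uses the honeycomb graph, which we draw in $\Z^2$ as follows. A point $(i,j)$ is a \emph{source} if $i-j\equiv1\pmod 3$ and a \emph{sink} if $i-j\equiv2\pmod3$. Each source is joined to its translates by $(1,0)$, $(0,-1)$ and $\zeta=(-1,1)$. The remaining points are the centres of the hexagons.

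\begin{prop}\label{P:match}
There is an absolute constant $C_0$ with the following property. Let $H$ be a connected induced subgraph of the honeycomb with $h$ vertices, on which $i+j$ varies by at most $4$. If $n\ge C_0h$, there is an admissible pair whose Euler number is the number of perfect matchings of $H$. It satisfies $\beta_0=0$, $\beta_k\le C_0$ for all $k$, and $\dim V\le C_0h$.
\end{prop}

\begin{proof}
Put $a_k=1$ at the vertices $k$ of $H$. For a source $k$ of valency $e$ in $H$, put $w_k=3-e$ and $w_{k+\zeta}=3$. For a sink $k$ of $H$, put $w_k=3$ and $w_{k+\zeta}=1$. These rules are consistent, and all other $a_k$ and $w_k$ are zero.

Let $c$ be the least value of $i+j$ on $H$. For each $k=(i,j)$, take $w_k$ Jordan blocks occupying the points $(c-j,j),\dots,(i,j)$. Each has length at most $5$. The first coordinates that occur lie in an interval of length $O(h)$, and each is used by boundedly many blocks. After a translation we may assume that they lie in $[1,n-1]$.

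Give the point $(i,j)$ the degree $i+nj$. The resulting $V$ satisfies the stated bounds. Its generators lie on a line $i+j=\text{constant}$, and $V$ and $a$ vanish where $i+j$ is smaller. This gives \eqref{E:adm}.

The quiver $\Gamma_a$ is $H$, directed from sources to sinks. So Lemma \ref{L:acyclic} applies, with $\alpha_k=1$ at the sources and $\alpha_k=-1$ at the sinks. Put $\xi_l=c_1(A_l^*)$. Eliminating the sources gives $\prod_k\bigl(\sum_{k\to l}\xi_l\bigr)$. Eliminating the sinks extracts the coefficient of $\prod_l\xi_l$, which counts the perfect matchings.
\end{proof}

\section{Prime divisors}\label{S:primes}

Call two non-singular integer $2\times2$ matrices $g_1,g_2$ a \emph{dense pair} if the matrices $g_i^2/\det g_i$ generate a Zariski dense subgroup of $SL_2$. This holds for $\sm{1&1\\0&1}$ and $\sm{1&0\\1&1}$. It also holds if each $g_i$ has real eigenvalues of different absolute values and the two have no common eigenvector. Indeed, the Zariski closure then contains two maximal tori which lie in no common Borel subgroup.

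\begin{lemma}\label{L:expand}
Fix a dense pair $g_1,g_2$, an integer row vector $u$ and an integer column vector $u'$. There is a constant $C$ such that, for every large prime $p$, some product $g$ of at most $C\log p$ factors $g_1^2$, $g_2^2$ satisfies $p\mid ugu'$.
\end{lemma}

\begin{proof}
Put $h_i=g_i^2/\det g_i$. For large $p$, the $h_i$ generate $G=SL_2(\F_p)$, by strong approximation \cite{MVW}. The resulting Cayley graphs form a family of expanders, by \cite[Theorem 1]{SV}. Since $|h_i^{-1}X\setminus X|=|h_iX\setminus X|$, there is $c>0$ independent of $p$ such that
\[
|X\cup h_1X\cup h_2X|\ge(1+c)|X|\quad\text{whenever } |X|\le|G|/2.
\]
So the words in $h_1,h_2$, without inverses, of length at most a constant times $\log p$ cover more than half of $G$. Products of two such words cover $G$. Now use the transitivity of $G$ on the lines of $\F_p^2$.
\end{proof}

\begin{prop}\label{P:primes}\hfill
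\begin{enumerate}
\item Every prime $p$ divides a non-zero $c^\nu_{\gamma\rho}$, as in Proposition \ref{P:LR}, with $m+\nu_1=O(\log p)$.
\item Every prime $p$ divides a non-zero $K(\gamma,\nu)$, as in Proposition \ref{P:double}, with $m+l+\gamma_1+\nu_1=O(\log p)$.
\item Every large prime $p$ divides the non-zero number of perfect matchings of a graph $H$, as in Proposition \ref{P:match}, with $h=O(\log p)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $m\ge3$ and $\gamma_m=\rho_m=0$. Take $(\gamma_i-\gamma_{i+1},\rho_i-\rho_{i+1})$ to be $(1,1)$ for $i=1$ and $i=m-1$, and either $(1,0)$ or $(0,1)$ for each $i$ in between. Put $\nu=\gamma+\rho-(1,0,\dots,0,-1)$.

Let $U^-$ be the negative part of $U(\Gsl_m)$. By \cite{PRV}, $c^\nu_{\gamma\rho}$ is the dimension of the part of weight $\nu-\gamma-\rho$ of
\[
U^-\Big/\Bigl(\sum_iU^-f_i^{\,\partial_i\gamma}+\sum_if_i^{\,\partial_i\rho}\,U^-\Bigr).
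\]
In this weight, $U^-$ has a basis of products in which each $f_i$ occurs once. They are indexed by the orientations of the path on $1,\dots,m-1$. The products that survive in the quotient are those with no sink where $\gamma_i=\gamma_{i+1}$ and no source where $\rho_i=\rho_{i+1}$. Counting these edge by edge gives
\[
c^\nu_{\gamma\rho}=(1,1)\,g\,(1,1)^{\mathrm T},
\]
where $g$ is an arbitrary product of $m-3$ factors $\sm{1&1\\0&1}$ and $\sm{1&0\\1&1}$. This number is positive, and Lemma \ref{L:expand} deals with all large $p$. The powers of one factor give every integer greater than $1$, which deals with the remaining primes.

(2) Choose $h_1,\dots,h_l\in\{2,3\}$ with $l\ge2$ and $h_1=h_l=2$, and put $m=2l$. Define $\gamma$ and $\nu$ by
\begin{gather*}
\gamma_{2i-1}-\gamma_{2i}=h_i-1,\qquad\gamma_{2i}=\gamma_{2i+1},\qquad\gamma_{2l}=0,\\
\nu^0_i=\gamma_{2i-1}+\gamma_{2i},\qquad\nu=\nu^0-(1,0,\dots,0,-1).
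\end{gather*}
Weyl's character formula, relative to the Levi subgroup $GL_2^{\,l}$ of $GL_{2l}$, expresses
\[
s_\gamma(z_1,z_1,\dots,z_l,z_l)\prod_{i<j}(1-z_j/z_i)^4
\]
as a signed sum over the ways of dividing the numbers $b_j=\gamma_j+2l-j$ into a sequence of $l$ pairs. Put $t_i=z_{i+1}/z_i$. Each term is the product of the differences within the pairs, times $z^{\nu^0}\prod_it_i^{c_i}$. Here $c_i$ is $b_1+\dots+b_{2i}$ minus the sum of the first $i$ pairs.

The number $K(\gamma,\nu)$ is the coefficient of $z^{\nu^0}t_1\cdots t_{l-1}$ in this sum divided by $\prod_{i<j}(1-z_j/z_i)^3$. So only terms with all $c_i\in\{0,1\}$ matter. These arise by exchanging $b_{2i}$ and $b_{2i+1}$ whenever $c_i=1$. Such a term has coefficient
\[
(-1)^{\sum c_i}\prod_{i=1}^l(h_i+c_{i-1}+c_i),\qquad c_0=c_l=0.
\]
The denominator supplies the other $t_i$, and contributes $3\cdot4^{e-1}$ for each maximal run of $e$ consecutive indices in $[1,l-1]$ with $c_i=0$. Summing over the $c_i$ gives
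\begin{equation}\label{E:K}
K(\gamma,\nu)=(2,3)\,M_{h_{l-1}}\cdots M_{h_2}\begin{pmatrix}6\\-3\end{pmatrix},\qquad
M_h=\begin{pmatrix}4h&3h+3\\-h-1&-h-2\end{pmatrix}.
\end{equation}

Each $M_h$ preserves the set of vectors $(e,-f)^{\mathrm T}$ with $e\ge2f>0$. Indeed, the image $(e',-f')^{\mathrm T}$ has $e'-2f'=(h-1)(2e-f)$ and $f'\ge hf$. Hence $K(\gamma,\nu)>0$. The eigenvalues of $M_2$ are $5$ and $-1$, and those of $M_3$ are $(7\pm\sqrt{97})/2$. So these matrices form a dense pair, and Lemma \ref{L:expand} deals with all large $p$. For the remaining primes use $K((p-1),(p-1))=p$.

(3) Put $u=(-2,1)$ and $u'=(-1,2)$, and choose $c_1,\dots,c_l\in\{1,2\}$. Let $H$ be the chain of hexagons whose centres advance by $c_1$ steps $u$, then $c_1$ steps $u'$, then $c_2$ steps $u$, then $c_2$ steps $u'$, and so on. The function $i+j$ varies by at most $2$ on the centres, and hence by at most $4$ on $H$.

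The subgraph $H$ is induced. An extra edge would join two of its hexagons whose centres differ, up to sign, by $u+u'$, $u-2u'$ or $u'-2u$. Only the first difference occurs in the chain, and in that case the edge lies on the intervening hexagon.

We count matchings by the classical recursion of \cite{GD}. For an initial part of the chain, let $e$ be the number of perfect matchings. Let $f$ be the number of them which contain the edge along which the next hexagon is attached. For one hexagon, $(e,f)=(2,1)$. The four vertices added with a new hexagon are either matched among themselves, or the two outer ones are matched to the ends of the attaching edge. So $(e,f)$ becomes $(e+f,f)$ if the chain continues straight on, and $(e+f,e)$ if it turns. Hence the number of perfect matchings of $H$ is
\[
(1,0)\,B_{c_l}^2\cdots B_{c_1}^2\,(2,1)^{\mathrm T}>0,\qquad B_c=\begin{pmatrix}1&c\\1&c-1\end{pmatrix}.
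\]
The eigenvalues of $B_1$ and $B_2$ are $(1\pm\sqrt5)/2$ and $1\pm\sqrt2$. So these matrices form a dense pair, and Lemma \ref{L:expand} applies.
\end{proof}

\section{Decomposition numbers}\label{S:decomp}

In this section $p$ is a prime with $p=n$ or $p\nmid n$, and $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{T:sharp}
For a composition $\Bn$ of $n$, the following are equivalent:
\begin{enumerate}
\item $d^{\,p}_{\lambda\mu}=d^{\,0}_{\lambda\mu}$ for all $\Bt$ and all $\lambda,\mu\in\CP_\Bt$;
\item $n_j\le2$ for all $j$.
\end{enumerate}
If some $n_j\ge3$, then (1) fails for a pair of $n$-regular partitions of size at most $Cn\log^2p$.
\end{theorem}

\begin{proof}
Corollary \ref{C:free} shows that (2) implies (1). Suppose that $n_j\ge3$. Propositions \ref{P:primes}(1) and \ref{P:LR} give a basic pair whose Euler number is a non-zero multiple of $p$. It has $d=O(\log p)$ Jordan blocks, each of length $O(n\log p)$. By Corollary \ref{C:basic} there are $n$-regular $\lambda$ and $\mu$ of the required size with $d^{\,p}_{\lambda\mu}>d^{\,0}_{\lambda\mu}$.

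For $s=d+\sigma_{j-1}$, these partitions differ only in nodes of residues $\sigma_{j-1}+1$ and $\sigma_{j-1}+2$. Both residues lie strictly between $\sigma_{j-1}$ and $\sigma_j$, so $\Bt_\lambda=\Bt_\mu$.
\end{proof}

\begin{theorem}\label{T:James}\hfill
\begin{enumerate}
\item For every $n\ge2$ there are $n$-regular partitions $\lambda,\mu$ with $d^{\,p}_{\lambda\mu}>d^{\,0}_{\lambda\mu}$, of size at most $Cn\log^2p$ and hence of $n$-weight at most $C\log^2p$.
\item If $n\ge C\log p$, there are $n$-regular partitions $\lambda,\mu$ with $d^{\,p}_{\lambda\mu}>d^{\,0}_{\lambda\mu}$ of $n$-weight at most $C\log p$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n\ge3$, part (1) follows from Theorem \ref{T:sharp} with $\Bn=(n)$. For $n=2$, it follows from Propositions \ref{P:primes}(2) and \ref{P:double} and Corollary \ref{C:basic}.

In (2), part (1) and the choice of $C$ take care of any finite set of primes. So let $p$ be large, and let $(V,a)$ be given by Propositions \ref{P:primes}(3) and \ref{P:match}. Its Euler number is a non-zero multiple of $p$. List its Jordan blocks so that the $j$-th has residues $b_j,b_j+1,\dots,c_j$, where $1\le b_j\le c_j\le n-1$ and $b_1\ge\dots\ge b_d$.

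Consider the abacus in which row $j$ has beads on the runners $0,\dots,b_j-1$, for $1\le j\le d$. Let all earlier rows be full and all later rows empty. This displays an $n$-core $\kappa$. Form $\Lambda$ by moving the last bead of row $j$ to runner $c_j$, for each $j$. The rows of $\Lambda/\kappa$ have the required residue sequences. No two of them share an edge, so every shuffle of these sequences comes from a standard tableau. In particular $\Bi(0)$ does. Proposition \ref{P:transfer} now gives $\lambda$ and $\mu$ in the block of $\Lambda$.

For $k\ne0$, the core $\kappa$ has no removable $k$-node. It has $e_k\le\beta_k$ addable $k$-nodes, one for each $j$ with $b_j=k$. The usual formula for the weight in terms of the content shows that $\Lambda$ has $n$-weight
\[
\sum_ke_k\beta_k-\frac12\sum_k(\beta_k-\beta_{k+1})^2\le\sum_k\beta_k^2\le C_0\dim V=O(\log p).\qedhere
\]
\end{proof}

\begin{cor}\label{C:James}
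There is an absolute constant $p_0$ such that, for every $n\ge2$ and every $p\ge p_0$ as above, James's conjecture fails for a Hecke algebra of rank less than $np$. For the symmetric groups, its blockwise form fails for every $p\ge p_0$ in a block of weight $O(\log p)$.
\end{cor}

\begin{proof}
For large $p$ we have $C\log^2p<p$ and $C\log p\le p$. Apply Theorem \ref{T:James}.
\end{proof}

\begin{example}
Individual counterexamples do not need Lemma \ref{L:expand}. Let $n=2$, and take every $h_i=2$ in \eqref{E:K}. Then
\[
K(\gamma,\nu)=\tfrac32\bigl(3\cdot5^{\,l-2}-(-1)^l\bigr).
\]
For $l=9$ this is $12\cdot29297$, and $29297$ is prime. Here $m=18$, $\gamma_1=9$, $\nu_1=16$ and $\nu_9=2$. The pair in Proposition \ref{P:double} has $126$ Jordan blocks, each of length at most $53$. So James's conjecture fails for $v=-1$ and $p=29297$, in rank at most $\binom{126}2+126\cdot53=14553$.
\end{example}

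\begin{rem}\hfill
\begin{enumerate}
\item Apply Theorems \ref{T:tensor} and \ref{T:sharp} with $\Bn=(3)$. They show that, for every prime $p$, the $p$-canonical basis of some tensor product of fundamental $\Gsl_3$-modules differs from the canonical basis.
\item Theorem \ref{T:sharp} classifies the compositions $\Bn$. We have not classified the individual $\Bt$ for which equality holds; Corollary \ref{C:free} is only a sufficient condition. We also prove no lower bound to match the weights in Theorem \ref{T:James}, and we have not computed $C$ or $p_0$.
\end{enumerate}
\end{rem}

\end{document}
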